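\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Hk}{\mathcal{H}}
\newcommand{\Jac}{\mathcal{J}}
\newcommand{\Oh}{\mathcal{O}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Non-round local maxima of Perelman's entropy\\ on the five-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the Morse index and the nullity of Perelman's entropy at every
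simply connected Sasaki-Einstein five-manifold. For links of weighted
homogeneous hypersurface singularities the answer is purely algebraic. It
follows that the standard five-sphere carries non-round Einstein metrics which
are local maxima of the entropy and attract an open set of metrics under the
normalized Ricci flow. We exhibit eight isolated ones and four continuous
families, one of them with ten parameters.
\end{abstract}

\section{Introduction}

The second variation of Perelman's $\mathcal{W}$-functional was computed at
Einstein metrics by Cao-Hamilton-Ilmanen \cite{C-H-I}, at K\"ahler-Ricci
solitons by Tian-Zhu \cite{Ti-Zhu}, and at arbitrary metrics by Pali
\cite{Pal}, who isolated the contribution of the variation of the complex
structure. These formulas serve to decide which shrinking solitons are stable,
since only those are expected to model generic singularities of the Ricci
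flow. Hamilton conjectured that in dimension four the only linearly stable
simply connected positive Einstein manifolds are $S^4$ and $\mathbb{CP}^2$
(see \cite{Ca-Zhu}, \cite{Na-Oz}).

In higher dimension some stable homogeneous spaces are known, by the work of
Cao-He \cite{Ca-He} and Schwahn-Semmelmann-Weingart \cite{S-S-W}. (See
\cite{Sc-Se} for a survey.) For non-round metrics on spheres, and for
non-round manifolds with real Killing spinors, the results known to us all
prove instability. This is the case for B\"ohm's metrics \cite{G-H-P},
\cite{Ver}, for the examples studied by Wang-Wang \cite{Wa-Wa}, and for all
Sasaki-Einstein manifolds with $b_2>0$, by Semmelmann-Wang-Wang \cite{S-W-W}.
We show here that already on $S^5$ the round metric is not the only attractor
of the Ricci flow. We first fix the setting.

On a closed connected $n$-manifold $M$, Perelman \cite{Per} defines
\[
\mathcal{W}(g,f,\tau)\;=\;(4\pi\tau)^{-n/2}\int_M
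\Big[\tau\big(|\nabla f|^2+\Scal_g\big)+f-n\Big]e^{-f}\,dV_g\;.
\]
The entropy $\nu(g)$ is the infimum of $\mathcal{W}$ over all $\tau>0$ and all
$f$ such that $\int_M e^{-f}dV_g=(4\pi\tau)^{n/2}$. Our sign for the curvature
is such that $R_{ijij}$ is a sectional curvature. On $2$-tensors we set
\[
(\mathring{R}h)_{ij}=\sum_{k,l}R_{ikjl}\,h_{kl}\;,\qquad
(\dv h)_j=\sum_i\nabla_ih_{ij}\;,\qquad
L_g=\nabla^*\nabla-2\mathring{R}\;.
\]
A symmetric $2$-tensor with zero trace and zero divergence is called TT.

Assume that $\Ric_g=\lambda g$ with $\lambda>0$ and that $(M,g)$ is not a
round sphere. Then the Hessian of $\nu$ at $g$ has the following structure
\cite{C-H-I}, \cite{Ca-He}. Scalings and Lie derivatives of $g$ lie in its
kernel. Modulo these, it is diagonalized by the TT eigentensors $L_gh=\mu h$,
on which it has the sign of $-\mu$, and by the tensors $ug$ with
$\nabla^*\nabla u=\kappa u$, $\kappa>0$, on which it has the sign of
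$2\lambda-\kappa$. We denote by $\ind(g)$ and $\nul(g)$ the numbers of
positive and of zero entries in this diagonal form. The metric is
\emph{linearly stable} if $\ind(g)=0$, and \emph{strictly stable} if also
$\nul(g)=0$. It is \emph{dynamically stable} if every volume-normalized Ricci
flow starting sufficiently near $g$ exists for all time and, modulo
diffeomorphisms, stays in a prescribed neighborhood of $g$ and converges to an
Einstein metric.

Let now $(M,g)$ be a Sasaki-Einstein five-manifold \cite{Bo-Ga}. This means
that the cone $C=\R_{>0}\times M$, $\bar g=dr^2+r^2g$, is Ricci-flat and
K\"ahler with respect to a complex structure $J$. In particular $\Ric_g=4g$. We
identify $M$ with $\{r=1\}$ and set
\[
E=r\,\partial_r\;,\qquad \xi=JE\;,\qquad \eta=g(\xi,\cdot)\;.
\]
The Reeb field $\xi$ is a unit Killing field on $M$. A tensor on $M$ is
\emph{horizontal} if its contractions with $\xi$ vanish. Horizontal tensors
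split into types with respect to $J$. For $k\in\R$ we introduce the space of
complex $2$-forms
\[
\Hk_k\;=\;\Big\{\beta \text{ horizontal of type }(1,1)\;\Big|\;
d\eta\wedge\beta=0\,,\;\; d\beta=ik\,\eta\wedge\beta\Big\}\;,
\]
and we put $h_k=\dim_\C\Hk_k$. Conjugation gives $h_{-k}=h_k$. Let also $p_s$
be the dimension of the space of holomorphic functions $U$ on $C$ with
$EU=sU$. These numbers determine all the unstable and neutral directions.

\begin{theorem}\label{th-index}
Let $(M,g)$ be a closed simply connected Sasaki-Einstein five-manifold, not
isometric to the round sphere, and let $s_0=2\sqrt3-2$. Then $h_0=b_2(M)$ and
\begin{eqnarray*}
\ind(g)&=&\sum_{-2<k<2}h_k\;+\;2\sum_{-1<k<3}h_k\;+\;2\sum_{0<s<s_0}p_s\;,\\[2mm]
\nul(g)&=&2\,\big(h_1+h_2+h_3+p_{s_0}\big)\;.
\end{eqnarray*}
More precisely, the non-positive spectrum of $L_g$ on TT tensors consists of
the non-positive members of the list
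\[
k^2-4\ \text{ with multiplicity }h_k\;,\qquad
(k-3)(k+1)\ \text{ with multiplicity }2h_k\;,
\]
where $k\in\R$. The spectrum of the Laplacian on functions in the interval
$(0,12)$ consists of the numbers $s(s+4)$, $0<s<2$, with multiplicity $2p_s$.
\end{theorem}

No regularity of the Reeb foliation is assumed. When the Reeb orbits are
closed and short, the index becomes a topological invariant.

\begin{corollary}\label{cor-betti}
Let $(M,g)$ be a closed simply connected Sasaki-Einstein five-manifold whose
Reeb flow at time $2\pi/3$ is the identity. Then
\[
\ind(g)=3\,b_2(M)\;,\qquad \nul(g)=2\,h_3\;,
\]
and the first positive eigenvalue of the Laplacian is at least $12$.
\end{corollary}

Consider next a polynomial $F$ on $\C^4$ with an isolated singularity at the
origin, homogeneous of degree $d$ for positive integer weights
$w_1,\dots,w_4$ without common factor, such that $I=\sum_iw_i-d>0$. We call
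$(M,g)$ a \emph{Sasaki-Einstein link of $F$} if $(C,J)$ is biholomorphic to
$\{F=0\}\smallsetminus\{0\}$ in such a way that $\xi$ is a positive multiple
of the generator of the weighted circle action. Let $\Jac_\ell$ be the part of
degree $\ell$ of the Jacobian ring
$\C[z_1,\dots,z_4]/(\partial_1F,\dots,\partial_4F)$, with $\Jac_\ell=0$ if
$\ell\notin\Z$.

\begin{proposition}\label{prop-jac}
For a Sasaki-Einstein link of $F$ the Reeb flow at time $2\pi I/3$ is the
identity, $p_s$ is the dimension of the part of degree $sI/3$ of
$\C[z_1,\dots,z_4]/(F)$, and
\[
h_k\;=\;\dim\Jac_{\,d+(k-3)I/3}\;.
\]
\end{proposition}

Thus the index can be computed although the metric is known only through an
existence theorem. This leads to our main result.

\begin{theorem}\label{th-main}{\bf (Main Result).}

{\rm (A)} A Sasaki-Einstein link with $I=1$ is a local maximum of $\nu$ if and
only if $b_2(M)=0$. In this case it is dynamically stable.

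{\rm (B)} The standard sphere $S^5$ carries twelve non-round Einstein metrics
with $\Ric=4g$ and pairwise distinct volumes which are local maxima of $\nu$
and dynamically stable. Eight of them are strictly stable. For each of these,
every normalized Ricci flow starting nearby converges to it, modulo
diffeomorphisms and scaling. The other four belong to families of such
metrics, transverse to the orbits of the diffeomorphism group, with $2$, $2$,
$4$ and $10$ real parameters.
\end{theorem}

One of the strictly stable metrics lives on the link of
$z_1^2+z_2^3+z_3^7+z_4^{41}$. As far as we know, no stable non-round Einstein
metric was previously known on a sphere of any dimension. We do not settle
Hamilton's conjecture in dimension four, and we make no claim about spheres of
dimension greater than five.

The metrics in theorem \ref{th-main} were constructed by
Boyer-Galicki-Koll\'ar \cite{B-G-K}; what we prove is their stability. Several
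ingredients of theorem \ref{th-index} also have precedents. The bound
$L_g\geqslant-4$ on TT tensors is due to Gibbons-Hartnoll-Pope \cite{G-H-P},
and unstable directions coming from harmonic $2$-forms are found in
\cite{S-W-W}. Modes attached to the spaces $\Hk_k$ occur in the Kaluza-Klein
analysis of Eager-Schmude-Tachikawa \cite{E-S-T}. Einstein deformations
induced by complex deformations are studied by van Coevering \cite{vC}. The
statement about functions is known \cite{Co-He}, \cite{He-Su}, and the gap
property of harmonic $1$-forms on cones that we use goes back to Cheeger-Tian
\cite{Ch-Ti}. The new point is that the spaces $\Hk_k$ account for \emph{all}
the TT eigentensors with non-positive eigenvalue.

\section{Homogeneous harmonic tensors on the cone}

From now on $(M,g)$ is as in theorem \ref{th-index}. Tensors are complex unless
stated otherwise, and tensors on $M$ are pulled back to $C$ without change of
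notation. The Levi-Civita connection $\bar\nabla$ of the cone satisfies
$\bar\nabla E=\mathrm{Id}$ and $\bar\nabla\xi=J$. Its curvature vanishes as
soon as one entry is $E$ or $\xi$. The K\"ahler form is
\[
\bar\omega\;=\;r\,dr\wedge\eta+\tfrac12\,r^2d\eta\;,
\]
and $\theta=dr/r+i\eta$ has type $(1,0)$. Since $C$ is simply connected it
carries a parallel $(3,0)$-form $\Omega\neq0$. We have $\Lie_E\Omega=3\Omega$
and $\Lie_\xi\Omega=3i\Omega$. Therefore
\begin{equation}\label{Omega}
\Omega=r^3\,\theta\wedge\sigma\;,\qquad \Lie_\xi\sigma=3i\sigma\;,
\end{equation}
where $\sigma=r^{-3}\iota_E\Omega$ is a nowhere vanishing horizontal
$(2,0)$-form on $M$.

Let $\Box$ be the Lichnerowicz Laplacian of $\bar g$. On differential forms it
is the Hodge Laplacian. As $\bar g$ is Ricci-flat, it equals
$\bar\nabla^*\bar\nabla$ on $1$-forms and $L_{\bar g}$ on $2$-tensors. It
commutes with all parallel bundle maps, with $d$ and $d^*$, and with the
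divergence of $2$-tensors \cite{Lic}, \cite{Se-We}. We call a tensor $T$
\emph{harmonic} if $\Box T=0$.

A tensor $T$ has \emph{degree} $z\in\C$ if $T=r^zT_0$ with
$\bar\nabla_ET_0=0$. Thus $r^{z+p}\,t$ has degree $z$ if $t$ is a covariant
$p$-tensor on $M$. Parallel bundle maps preserve the degree, covariant
differentiation lowers it by one, and contraction with $E$ raises it by one.

Let $D$ be the connection induced by $\bar\nabla$ on the restriction to $M$ of
a tensor bundle of $C$. Let $\alpha$ be a $1$-form and $h$ a trace-free
symmetric $2$-tensor on $M$. Then the following identities hold along $M$ (see
subsection \ref{apdx1} in the appendix):
\begin{eqnarray}
\bar\nabla^*\bar\nabla\,(r^zT_0)&=&D^*D\,T_0-z(z+4)\,T_0\;,\label{cone0}\\[1mm]
\Box\,(r^{z+1}\alpha)&=&\nabla^*\nabla\alpha+\alpha-z(z+4)\,\alpha
+2(\dv\alpha)\,dr\;,\label{cone1}\\[1mm]
\Box\,(r^{z+2}h)&=&L_gh-z(z+4)\,h+2\,(dr\otimes\dv h+\dv h\otimes dr)\;.
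\label{cone2}
\end{eqnarray}
By homogeneity, (\ref{cone2}) gives the following fact.

\begin{lemma}\label{lm-dict}
Let $h$ be a trace-free symmetric $2$-tensor on $M$. Then $r^{z+2}h$ is
harmonic if and only if $h$ is TT and $L_gh=z(z+4)h$.
\end{lemma}

\begin{lemma}\label{lm-gap}
Let $A$ be a harmonic $1$-form of degree $z$ on $C$.

{\rm (a)} If $-4<\re z\leqslant0$ then $A=0$. The same is true for harmonic
$(2,0)$-forms.

{\rm (b)} If $A\neq0$, $A(E)=0$ and $-4<\re z\leqslant1$, then $z=1$ and the
restriction of $A$ to $M$ is dual to a Killing field.
\end{lemma}

\begin{proof}
Assume $A\neq0$ and $\re z>-4$. By (\ref{cone0}) the number $z(z+4)$ is an
eigenvalue of $D^*D$, so it is real and non-negative. This says that
$(z+2)^2\geqslant4$. Hence $z$ is real and $z\geqslant0$.

If $z=0$ then $A$ is parallel. The function $v=A(\partial_r)$ on $M$ then
satisfies $dv=A|_{TM}$ and $\nabla dv=-vg$. Since $M$ is not the round sphere,
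Obata's theorem gives $v=0$, and so $A=0$. This proves (a) for $1$-forms. The
case of $(2,0)$-forms follows, because $\Omega$ and $\bar g$ induce a parallel
isomorphism $\Lambda^{2,0}\simeq\Lambda^{0,1}$.

In (b) we can write $A=r^{z+1}\alpha$. By (\ref{cone1}) we have $\dv\alpha=0$
and $\nabla^*\nabla\alpha=\big(z(z+4)-1\big)\alpha$. The Bochner formula for
divergence-free $1$-forms yields
\[
\frac12\int_M|\Lie_{\alpha^\sharp}g|^2\;=\;\int_M\big(|\nabla\alpha|^2-4|\alpha|^2\big)
\;=\;(z-1)(z+5)\int_M|\alpha|^2\;.
\]
As $0\leqslant z\leqslant1$, both sides vanish.
\end{proof}

\begin{lemma}\label{lm-contr}
If $T$ is a harmonic $2$-tensor on $C$, not necessarily symmetric, and
$\dv T=0$, then the $1$-form $T(E,\cdot)$ is harmonic.
\end{lemma}

\begin{proof}
From $\bar\nabla E=\mathrm{Id}$ we get
\[
\bar\nabla^*\bar\nabla\big(T(E,\cdot)\big)
\;=\;(\bar\nabla^*\bar\nabla T)(E,\cdot)-2\dv T
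\;=\;2(\mathring{R}_{\bar g}T)(E,\cdot)\;.
\]
The last term is zero since one entry of the curvature is $E$.
\end{proof}

\section{The second variation at a Sasaki-Einstein metric}

The first step is to remove the components along the Reeb field.

\begin{lemma}\label{lm-hor}
A TT tensor $h$ with $L_gh=\mu h$ and $\mu\leqslant0$ is horizontal.
\end{lemma}

\begin{proof}
We may assume that $h$ is real. Set
\begin{equation}\label{root}
z\;=\;-2+\sqrt{\mu+4}\;,\qquad\text{so that}\qquad z(z+4)=\mu\;,\quad
-2\leqslant\re z\leqslant0\;.
\end{equation}
(The root is imaginary if $\mu<-4$.) By lemma \ref{lm-dict} the tensor
$H=r^{z+2}h$ is harmonic of degree $z$, and so is $T=H(J\cdot,\cdot)$. The
$1$-form $\dv T$ is harmonic of degree $z-1$, so it vanishes by lemma
\ref{lm-gap}(a). Let $\alpha=h(\xi,\cdot)$. By lemma \ref{lm-contr},
\[
A\;=\;T(E,\cdot)\;=\;r^{z+2}\alpha
\]
is harmonic of degree $z+1$. Moreover $A(E)=0$. Lemma \ref{lm-gap}(b) shows
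that $\alpha$ is dual to a Killing field, possibly zero.

For any such $\alpha$, the tensor $S=\eta\otimes\alpha+\alpha\otimes\eta$ and
the function $u=\alpha(\xi)$ satisfy
\begin{equation}\label{killing}
L_gS\;=\;12\,S-8\,u\,g-2\,\nabla du\;.
\end{equation}
(See subsection \ref{apdx2}.) A TT tensor is $L^2$-orthogonal to $ug$ and to
$\nabla du$. Pairing (\ref{killing}) with $h$ therefore gives
\[
0\;=\;(12-\mu)\int_M\langle h,S\rangle\;=\;2\,(12-\mu)\int_M|\alpha|^2\;,
\]
and thus $\alpha=0$.
\end{proof}

We next translate horizontal symmetric tensors into forms. Let $P$ be the bundle
of horizontal $(1,1)$-forms $\beta$ with $d\eta\wedge\beta=0$. For a section
$\beta$ of $P$, the forms $\beta$ and $\theta\wedge\beta$ are primitive on $C$,
of types $(1,1)$ and $(2,1)$. Hence the Hodge operator of the cone satisfies
\begin{equation}\label{star}
*\beta=-\bar\omega\wedge\beta=-r\,dr\wedge\eta\wedge\beta\;,\qquad
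*(\theta\wedge\beta)=\pm i\,\theta\wedge\beta\;,
\end{equation}
with a universal sign.

The bundle of horizontal trace-free symmetric $2$-tensors splits by type as
$S^{1,1}\oplus S^{0,2}\oplus S^{2,0}$. The map $\phi(h)=h(J\cdot,\cdot)$ is an
isomorphism $S^{1,1}\to P$. To treat $S^{0,2}$, consider on $C$ the parallel
isomorphism
\[
\Psi:\Lambda^{0,1}\otimes\Lambda^{0,1}\longrightarrow\Lambda^{2,1}\;,\qquad
\Psi(a\otimes b)=a\wedge\iota_{b^\sharp}\Omega\;.
\]
Define $\psi(a\otimes b)=a\wedge\iota_{b^\sharp}\sigma$ in the same way for
horizontal $(0,1)$-forms on $M$. In a horizontal unitary coframe
$\zeta^1,\zeta^2$, the map $\psi$ sends
$\sum h_{ab}\,\bar\zeta^a\otimes\bar\zeta^b$ to a fixed non-zero multiple of
$\sum_a\bar\zeta^a\wedge(h_{a1}\zeta^2-h_{a2}\zeta^1)$. This form is primitive
exactly when $h_{12}=h_{21}$. So $\psi$ is an isomorphism $S^{0,2}\to P$, and
by (\ref{Omega})
\begin{equation}\label{Psi}
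\Psi(r^{z+2}h)\;=\;r^{z+3}\,\theta\wedge\psi(h)\;.
\end{equation}

\begin{lemma}\label{lm-constr}
Let $\beta\in\Hk_k$. Then $\phi^{-1}\beta$ and $\psi^{-1}\beta$ are TT
eigentensors of $L_g$, with eigenvalues $k^2-4$ and $(k-3)(k+1)$ respectively.
\end{lemma}

\begin{proof}
Set $B=r^k\beta$ and $\gamma=r^k\theta\wedge\beta$. The definition of $\Hk_k$
gives
\[
dB=k\,\gamma\;,\qquad
d\gamma=d(\theta\wedge B)=i\,d\eta\wedge B-k\,\theta\wedge\gamma=0\;.
\]
By (\ref{star}) the form $\gamma$ is also coclosed, and
$d*B=-k\,\bar\omega\wedge\gamma=0$. Thus $\Box\gamma=0$ and
$\Box B=k\,d^*\gamma=0$. Using (\ref{Psi}) we see that the tensors
$r^k\phi^{-1}\beta$ and $r^{k-1}\psi^{-1}\beta$ are harmonic. Lemma
\ref{lm-dict} applies with $z=k-2$ and $z=k-3$.
\end{proof}

The following converse is the key step. It is here that the dimension is used
in an essential way, through the identities (\ref{star}).

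\begin{lemma}\label{lm-compl}
For $\mu\leqslant0$, the space $V_\mu$ of TT solutions of $L_gh=\mu h$ is
\[
V_\mu\;=\;\bigoplus_{k^2-4=\mu}\phi^{-1}\Hk_k\;\;\oplus
\bigoplus_{(k-3)(k+1)=\mu}\Big(\psi^{-1}\Hk_k\oplus\overline{\psi^{-1}\Hk_k}\Big)\;.
\]
\end{lemma}

\begin{proof}
One inclusion is lemma \ref{lm-constr}. The sum is direct because
$\Lie_\xi=ik$ on $\Hk_k$.

Let $h\in V_\mu$ and let $z$ be as in (\ref{root}). By lemma \ref{lm-hor}, $h$
is horizontal. The type decomposition on $C$ is parallel, so the three
components of $r^{z+2}h$ are harmonic. By lemma \ref{lm-dict} the components of
$h$ in $S^{1,1}$, $S^{0,2}$, $S^{2,0}$ belong to $V_\mu$. The Reeb flow acts
unitarily on the finite dimensional space $V_\mu$ and preserves types. After
conjugation if needed, we may therefore assume that $h$ is an eigenvector of
$\Lie_\xi$ and a section of $S^{1,1}$ or of $S^{0,2}$. Set $\beta=\phi(h)$ or
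$\beta=\psi(h)$ accordingly. In view of (\ref{Omega}) we have
$\Lie_\xi\beta=ik\beta$ for some $k\in\R$. We claim that
\begin{equation}\label{closed}
d(\eta\wedge\beta)\;=\;0\;.
\end{equation}

In the first case $B=r^{z+2}\beta$ is a harmonic $2$-form of degree $z$. Then
$d^*B$ is a harmonic $1$-form of degree $z-1$, which vanishes by lemma
\ref{lm-gap}(a). By (\ref{star}) the form $r^{z+3}dr\wedge\eta\wedge\beta$ is
closed. This is (\ref{closed}).

In the second case $\gamma=r^{z+3}\theta\wedge\beta$ is a harmonic $3$-form of
degree $z$, by (\ref{Psi}). The $2$-form $d^*\gamma$ is harmonic,
divergence-free and of degree $z-1$. By lemma \ref{lm-contr} the $1$-form
$\iota_Ed^*\gamma$ is harmonic of degree $z$, so it vanishes by lemma
\ref{lm-gap}(a). Equivalently $dr\wedge d*\gamma=0$, and (\ref{star}) turns
this into $dr\wedge d\gamma=0$. So the pull-back of $\gamma$ to $M$, which is
$i\eta\wedge\beta$, is closed. The claim is proved.

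Since $d\eta\wedge\beta=0$, equation (\ref{closed}) says that
$\eta\wedge d\beta=0$. Contracting with $\xi$ we obtain
\[
d\beta\;=\;\eta\wedge\iota_\xi d\beta\;=\;\eta\wedge\Lie_\xi\beta
\;=\;ik\,\eta\wedge\beta\;.
\]
Thus $\beta\in\Hk_k$. If $h\neq0$, lemma \ref{lm-constr} gives the required
relation between $k$ and $\mu$.
\end{proof}

We can now prove theorem \ref{th-index}.

\begin{proof}
The assertion on the spectrum of $L_g$ is lemma \ref{lm-compl}.

Let $u$ be an eigenfunction of the Laplacian with eigenvalue $s(s+4)$, where
$0<s<2$. We may assume that $\xi u=iqu$ with $q\in\R$. By (\ref{cone0}) the
function $U=r^su$ is harmonic. Hence $\partial U$ and $\bar\partial U$ are
harmonic $1$-forms of degree $s-1$, and
\[
\partial U(E)=\tfrac12(s+q)\,U\;,\qquad \bar\partial U(E)=\tfrac12(s-q)\,U\;.
\]
Lemma \ref{lm-gap}(b) implies $(s-q)\,\partial U-(s+q)\,\bar\partial U=0$.
Comparing types, we see that $U$ is holomorphic if $q\geqslant0$ and
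anti-holomorphic if $q\leqslant0$. Conversely holomorphic and anti-holomorphic
functions are harmonic, and a non-zero function of positive degree cannot be
both. So the multiplicity of $s(s+4)$ is $2p_s$.

We have $2\lambda=8=s_0(s_0+4)$. The formulas for $\ind(g)$ and $\nul(g)$
follow by counting signs and using $h_{-k}=h_k$.

It remains to show that $h_0=b_2(M)$. A $2$-form on $M$ is closed and coclosed
if and only if its pull-back to $C$ is. By the proof of lemma \ref{lm-constr}
this holds for the elements of $\Hk_0$. Conversely let $\beta$ be a real
harmonic $2$-form on $M$. On $C$ it is harmonic of degree $-2$. Its
$(2,0)$-part vanishes by lemma \ref{lm-gap}(a). The function
$\langle\beta,\bar\omega\rangle$ is harmonic of degree $-2$, so it vanishes by
(\ref{cone0}). Thus $\beta$ is primitive of type $(1,1)$. From
$\iota_E\beta=0$ we get $\iota_\xi\beta=0$, and so $\beta\in\Hk_0$.
\end{proof}

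Corollary \ref{cor-betti} follows at once.

\begin{proof}
The Reeb orbits of a Sasaki structure on the round sphere are great circles, of
length $2\pi$. So $M$ is not round and theorem \ref{th-index} applies. The
operator $\Lie_\xi$ acts as $ik$ on $\Hk_k$ and as $is$ on holomorphic
functions of degree $s$. By the assumption, $h_k=0$ unless $k\in3\Z$, and
$p_s=0$ unless $s\in3\Z$.
\end{proof}

\section{Variations of the complex structure of the cone}

In this section $(M,g)$ is a Sasaki-Einstein link of $F$. It is simply
connected by \cite{Mil}. We write $\xi=c\,\xi_0$, where $c>0$ and $\xi_0$
generates the action $z_j\mapsto e^{iw_jt}z_j$. The hypersurface $\{F=0\}$ is
normal, so holomorphic functions on $C$ extend across the vertex.

We say that an object has \emph{charge} $k$ if $\Lie_\xi$ acts on it as $ik$.
Only charges $k\in c\,\Z$ occur. The quotient $\pi:C\to Z=C/\C^*$ is a compact
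complex orbifold surface, on which $\frac12d\eta$ is a K\"ahler-Einstein form
with Einstein constant $6$ (see \cite{Bo-Ga}). Holomorphic functions of charge
$k$ are the sections of a hermitian orbifold line bundle $N_k$ over $Z$, whose
curvature form is a positive multiple of $k\,d\eta$. Horizontal forms of charge
$k$ on $M$ are the $N_k$-valued forms on $Z$, and the Chern connection acts on
them as
\[
d_H\;=\;d-ik\,\eta\wedge\;.
\]
For an equivariant holomorphic bundle $\mathcal{F}$ over $C$, let
$H^q(\mathcal{F})_k$ be the part of charge $k$ of $H^q(C,\mathcal{F})$. It is
the cohomology on $Z$ of the sheaf of sections of charge $k$, as one sees by
averaging \v{C}ech cochains of an invariant Stein cover. For every $k$, either
$N_k$ is negative or $N_k\otimes K_Z^{-1}$ is positive. The Kodaira-Baily
vanishing theorem \cite{Bai} therefore gives
\begin{equation}\label{kodaira}
H^1(\Oh_C)_k\;=\;0\qquad\text{for all }k\;.
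\end{equation}

\begin{lemma}\label{lm-cohom}
For all $k$ we have $\Hk_k\simeq H^1(T_C)_{k-3}$.
\end{lemma}

\begin{proof}
Let $\beta$ be a $\bar\partial$-harmonic $N_k$-valued $(1,1)$-form on $Z$. Its
total degree equals $\dim_\C Z$, so the curvature term in the Akizuki-Nakano
identity vanishes. Hence $\beta$ is $d_H$-closed and $d_H$-coclosed. Write
$\beta=\beta_0+v\,d\eta$ with $\beta_0$ primitive. These are the anti-self-dual
and self-dual parts of $\beta$, so both are $d_H$-closed. Thus
$\beta_0\in\Hk_k$ and $d_Hv=0$. Since $d_H^2v=-ikv\,d\eta$, the function $v$ is
zero if $k\neq0$ and constant if $k=0$. Conversely all such forms are harmonic.
By the Hodge theorem,
\[
H^1(\pi^*\Omega^1_Z)_k=\Hk_k\quad(k\neq0)\;,\qquad
H^1(\pi^*\Omega^1_Z)_0=\Hk_0\oplus\C\,d\eta\;.
\]
Contraction with $E$ gives the exact sequence
\[
0\longrightarrow\pi^*\Omega^2_Z\longrightarrow\Omega^2_C
\longrightarrow\pi^*\Omega^1_Z\longrightarrow0\;.
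\]
The first bundle is trivialized by $\iota_E\Omega$. By (\ref{kodaira}),
$H^1(\Omega^2_C)_k$ is the kernel of the connecting map
$H^1(\pi^*\Omega^1_Z)_k\to H^2(\pi^*\Omega^2_Z)_k$. The class of $\beta$ is
represented on $C$ by $r^k\beta$. This form lifts to $r^k\theta\wedge\beta$,
and
\[
\bar\partial(r^k\theta\wedge\beta)\;=\;i\,r^k\,d\eta\wedge\beta\;.
\]
So the connecting map vanishes on $\Hk_k$, and it does not vanish on $d\eta$
because $\int_Zd\eta\wedge d\eta\neq0$. We obtain
$H^1(\Omega^2_C)_k\simeq\Hk_k$. Finally $V\mapsto\iota_V\Omega$ is an
isomorphism $T_C\to\Omega^2_C$ which raises the charge by $3$.
\end{proof}

We now prove proposition \ref{prop-jac}. The description of $H^1(T_C)$ used
here is classical \cite{Sch}.

\begin{proof}
The Poincar\'e residue of $dz_1\wedge\dots\wedge dz_4/F$ is a nowhere vanishing
holomorphic $3$-form on $C$ of charge $cI$. Its ratio with $\Omega$ extends
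across the vertex, and so does the inverse ratio. The ratio is thus non-zero at
the vertex and has charge zero. Hence $c=3/I$. This proves the assertion on the
Reeb flow and, by normality, the assertion on $p_s$.

Consider the exact sequence
\begin{equation}\label{normal}
0\longrightarrow T_C\longrightarrow T_{\C^4}|_C
\stackrel{dF}{\longrightarrow}\Oh_C\longrightarrow0\;,
\end{equation}
in which $dF$ raises the charge by $cd$. The middle term has no first
cohomology in any charge, by (\ref{kodaira}). Moreover $F$ lies in the ideal
generated by its partial derivatives. So the connecting map is an isomorphism
\begin{equation}\label{delta}
\delta:\Jac_\ell\longrightarrow H^1(T_C)_{c(\ell-d)}\;.
\end{equation}
The formula for $h_k$ follows from lemma \ref{lm-cohom}.
\end{proof}

\begin{lemma}\label{lm-integr}
Assume $I=1$. Then $g$ belongs to a smooth family of Einstein metrics with
$\Ric=4g$, parametrized by a neighborhood of $0$ in $\Jac_d$, whose derivative
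at $0$ is an isomorphism onto the space of real TT tensors in $\ker L_g$.
\end{lemma}

\begin{proof}
We first check that $Z$ has no non-zero holomorphic vector field. By
(\ref{kodaira}) such a field lifts to a field of charge zero on $C$. The lift
is the restriction of a polynomial field $V$ of weight zero on $\C^4$, with
$dF(V)\in\C F$. Subtracting a multiple of $\sum w_jz_j\partial_j$ we can assume
$dF(V)=0$. The partial derivatives of $F$ form a regular sequence. So $V$ is a
combination, with polynomial coefficients, of the fields
$(\partial_iF)\partial_j-(\partial_jF)\partial_i$, $i\neq j$. Their weights
$d-w_i-w_j$ are positive because $w_1+\dots+w_4=d+1$. Hence $V=0$.

Identify $\Jac_d$ with a space of polynomials of degree $d$. For small
$Q\in\Jac_d$ the manifolds $C_Q=\{F+Q=0\}\smallsetminus\{0\}$ form a smoothly
and equivariantly trivial family, and their quotients form a smooth family of
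Fano orbifolds. At $Q=0$ the linearization of the Monge-Amp\`ere equation for a
K\"ahler-Einstein potential is, up to a constant, the operator
$\nabla^*\nabla-12$ on functions on $Z$. By Matsushima's theorem its kernel
consists of potentials of holomorphic vector fields, so it is invertible. The
implicit function theorem gives K\"ahler-Einstein metrics depending smoothly on
$Q$. They lift to Ricci-flat K\"ahler cone metrics on $C_Q$. In this way we get
a smooth family $g_Q$ of Sasaki-Einstein metrics on $M$, with $g_0=g$, and
complex structures $J_Q$ on their cones.

Let $\dot g$ be the derivative of $g_{tQ}$ at $t=0$. Since the Einstein
constant is fixed, the theorem of Berger-Ebin \cite[12.30]{Bes} gives
$\dot g=\Lie_Yg+h$, with $h$ a real TT tensor in $\ker L_g$. We may choose $Y$
to depend $\R$-linearly on $Q$. Pulling back $g_Q$ by the time-one flow of
$-Y$, we can therefore assume that $\dot g=h$ for all $Q$.

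Suppose that $h=0$. Then the cone metric is constant to first order in $t$.
So the derivative $\dot J$ of $J_{tQ}$ is parallel and skew-symmetric, and it
anti-commutes with $J$. It corresponds to a parallel $(2,0)$-form, which
vanishes by lemma \ref{lm-gap}(a). Thus the Kodaira-Spencer class of the family
$C_{tQ}$ is zero in $H^1(C,T_C)$. Up to sign this class is $\delta(Q)$, so
$Q=0$ by (\ref{delta}).

The map $Q\mapsto h$ is therefore injective. By corollary \ref{cor-betti} and
proposition \ref{prop-jac} its target has real dimension
$2h_3=2\dim_\C\Jac_d$. Hence it is an isomorphism.
\end{proof}

\section{Stable Einstein metrics on the five-sphere}

We need the following three published results.

\medskip
\noindent{\bf Stability} (Kr\"oncke \cite{Kro}). Let $g$ be a linearly stable
compact shrinking soliton. If every element of the kernel of the Hessian of
$\nu$ is tangent to a curve of solitons, then $g$ is a local maximum of $\nu$.
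If $g$ is a local maximum of $\nu$, then every normalized Ricci flow starting
sufficiently near $g$ exists for all time and, modulo diffeomorphisms, stays in
a prescribed neighborhood of $g$ and converges to a shrinking soliton.

\medskip
\noindent{\bf Existence} (Boyer-Galicki-Koll\'ar \cite{B-G-K}). Let
$F=z_1^{a_1}+\dots+z_4^{a_4}$, with $d=\mathrm{lcm}(a_1,\dots,a_4)$ and
$w_i=d/a_i$. Let $b_i$ be the greatest common divisor of $a_i$ and
$\mathrm{lcm}(a_j:j\neq i)$. If
\begin{equation}\label{bgk}
1\;<\;\sum_i\frac1{a_i}\;<\;1+\frac32\,
\min_{i,j}\Big\{\frac1{a_i}\,,\,\frac1{b_ib_j}\Big\}\;,
\end{equation}
then $F$ has a Sasaki-Einstein link.

\medskip
\noindent{\bf Topology} (Brieskorn \cite{Bri}, Smale \cite{Sma}). If two of
the exponents $a_i$ are each coprime to the other three, then this link is
diffeomorphic to $S^5$.

\medskip
We can now prove theorem \ref{th-main}.

\begin{proof}
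(A) By proposition \ref{prop-jac} and corollary \ref{cor-betti} we have
$\ind(g)=3b_2(M)$. So $g$ is not a local maximum if $b_2(M)>0$.

Assume $b_2(M)=0$. Then $g$ is linearly stable. The first positive eigenvalue
of the Laplacian is at least $12$. So, modulo scalings and Lie derivatives, the
kernel of the Hessian of $\nu$ consists of the TT tensors in $\ker L_g$. These
are integrable by lemma \ref{lm-integr}. By Kr\"oncke's theorem $g$ is a local
maximum, and nearby flows converge to nearby solitons.

Let $\Ric_{g'}+\nabla df=\lambda'g'$ be a soliton near $g$. The trace of this
equation shows that $\lambda'$ is near $4$ and that $df$ is small. After adding
a constant, the potential satisfies the standard identity
$\nabla^*\nabla f+|\nabla f|^2=2\lambda'f$. Unless it is zero, it is thus an
eigenfunction with eigenvalue near $8$ of the weighted Laplacian
$\nabla^*\nabla+\nabla_{\nabla f}$. By the min-max principle the first positive
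eigenvalue of this operator is greater than $11$ when $g'$ is near $g$. Hence
$g'$ is Einstein, and $g$ is dynamically stable.

\medskip
(B) Consider the following exponents. In each row the two underlined exponents
are each coprime to the other three, and $b$ is the greatest common divisor of
the remaining two.
\[
\begin{array}{l|l|r|c|c|r}
(a_1,a_2,a_3,a_4)&(w_1,w_2,w_3,w_4)&d&b&\dim\Jac_d&d^2/b\\ \hline
(2,3,\underline{7},\underline{41})&(861,574,246,42)&1722&1&0&2965284\\
(2,3,\underline{11},\underline{13})&(429,286,78,66)&858&1&0&736164\\
(2,\underline{3},\underline{7},40)&(420,280,120,21)&840&2&0&352800\\
(2,\underline{3},8,\underline{23})&(276,184,69,24)&552&2&0&152352\\
(2,4,\underline{5},\underline{19})&(190,95,76,20)&380&2&0&72200\\
(2,4,\underline{7},\underline{9})&(126,63,36,28)&252&2&0&31752\\
(3,3,\underline{4},\underline{11})&(44,44,33,12)&132&3&0&5808\\
(3,3,\underline{5},\underline{7})&(35,35,21,15)&105&3&0&3675\\ \hline
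(\underline{2},3,\underline{7},39)&(273,182,78,14)&546&3&1&99372\\
(\underline{2},3,9,\underline{17})&(153,102,34,18)&306&3&1&31212\\
(\underline{2},5,5,\underline{9})&(45,18,18,10)&90&5&2&1620\\
(\underline{2},\underline{3},7,35)&(105,70,30,6)&210&7&5&6300
\end{array}
\]
In every row $\sum_iw_i=d+1$. That is, $I=1$ and $\sum_i1/a_i=1+1/d$. Moreover
$a_i<d$ and $b_ib_j\leqslant b^2<d$, so (\ref{bgk}) holds. We obtain twelve
Sasaki-Einstein links, all diffeomorphic to $S^5$. By part (A) they are local
maxima of $\nu$ and dynamically stable.

Their volumes are $\pi^3b/(27d^2)$ (see subsection \ref{apdx3}). By the last
column these numbers are pairwise distinct, and they differ from the volume
$\pi^3$ of the round metric.

The space $\Jac_d$ has as a basis the monomials $\prod_iz_i^{n_i}$ with
$0\leqslant n_i\leqslant a_i-2$ and $\sum_in_i/a_i=1$. For an underlined
exponent the last equation forces $a_i$ to divide $n_i$, so $n_i=0$. No
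monomial is left in the first eight rows. In the last four rows the monomials
are respectively
\[
z_2z_4^{26}\;;\qquad z_2z_3^{6}\;;\qquad z_2^2z_3^3\,,\ z_2^3z_3^2\;;\qquad
z_3^{\,j}z_4^{35-5j}\quad(1\leqslant j\leqslant5)\;.
\]
This justifies the fifth column.

We have $\nul(g)=2\dim\Jac_d$, so the first eight metrics are strictly stable.
An Einstein metric with no TT tensor in $\ker L_g$ is isolated among Einstein
metrics, modulo diffeomorphisms and scaling \cite[Chapter 12]{Bes}. In these
eight cases the nearby flows therefore converge to $g$ itself. In the last four
cases the families are given by lemma \ref{lm-integr}. Their members are again
Sasaki-Einstein links with $I=1$ and $b_2=0$, so part (A) applies to all of
them.
\end{proof}

\section{Appendix}

\subsection{The Laplacian of the cone}\label{apdx1}

Let $\bar\nabla_ET_0=0$. The radial derivatives of $T_0$ vanish, so
$\bar\nabla^*\bar\nabla T_0=D^*DT_0$ along $M$. On a cone of dimension six we
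have $\bar\nabla^*\bar\nabla r^z=-z(z+4)r^{z-2}$. This gives (\ref{cone0}).

For $X$ tangent to $M$, a $1$-form $\alpha$ and a symmetric $2$-tensor $h$ on
$M$, the Gauss formula reads
\begin{eqnarray*}
D_X\,dr&=&X^\flat\;,\\
D_X\alpha&=&\nabla_X\alpha-\alpha(X)\,dr\;,\\
D_Xh&=&\nabla_Xh-dr\otimes h(X,\cdot)-h(X,\cdot)\otimes dr\;.
\end{eqnarray*}
Differentiating again and taking the trace we find
\begin{eqnarray*}
D^*D\alpha&=&\nabla^*\nabla\alpha+\alpha+2(\dv\alpha)\,dr\;,\\
D^*Dh&=&\nabla^*\nabla h+2h+2(dr\otimes\dv h+\dv h\otimes dr)
-2(\Tr h)\,dr\otimes dr\;.
\end{eqnarray*}
The first identity gives (\ref{cone1}). Along $M$ the curvature of the cone is
the curvature of $g$ minus the tensor of constant curvature one. For trace-free
$h$ this means $\mathring{R}_{\bar g}h=\mathring{R}_gh+h$. The second identity
then gives (\ref{cone2}).

\subsection{Symmetric products of Killing fields}\label{apdx2}

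We prove (\ref{killing}). Let $Y=\alpha^\sharp$ be a Killing field and set
\[
N\;=\;\sum_i\big(\nabla_i\eta\otimes\nabla_i\alpha+\nabla_i\alpha\otimes\nabla_i\eta\big)\;.
\]
Both $\eta$ and $\alpha$ are eigenforms of $\nabla^*\nabla$ with eigenvalue
$4$. Hence $\nabla^*\nabla S=8S-2N$. Since $\nabla\eta$ and $\nabla\alpha$ are
skew-symmetric, $N(X,X)=2\langle\nabla_X\xi,\nabla_XY\rangle$. Killing fields
are Jacobi fields along geodesics. So $u=\langle\xi,Y\rangle$ satisfies
\[
\nabla du(X,X)\;=\;2\langle\nabla_X\xi,\nabla_XY\rangle-2R(X,\xi,X,Y)\;,
\]
that is, $\nabla du=N-\mathring{R}S$. It follows that
\[
L_gS\;=\;8S-4\mathring{R}S-2\nabla du\;.
\]
The curvature of the cone vanishes on $\xi$, so
$R(X,\xi,X,Y)=u|X|^2-\eta(X)\alpha(X)$. Thus $\mathring{R}S=2ug-S$, and
(\ref{killing}) follows.

\subsection{The volume of a link}\label{apdx3}

On a Sasaki-Einstein link of $F$, the form $c\,\eta$ with $c=3/I$ is a
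connection form for the weighted circle action. Therefore $c\,d\eta/2\pi$
represents the first Chern class of $\Oh(1)$ on the hypersurface $Z$ of the
weighted projective space. The square of this class is $d/(w_1w_2w_3w_4)$. We
recover the known formula
\[
\Vol(M,g)\;=\;\frac18\int_M\eta\wedge d\eta\wedge d\eta
\;=\;\frac{\pi^3I^3}{27}\cdot\frac{d}{w_1w_2w_3w_4}\;.
\]
In the table $I=1$ and $a_1a_2a_3a_4=bd$, so the volume equals
$\pi^3b/(27d^2)$.

\end{document}
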